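\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Div}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\bS}{\mathbb S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\sE}{\mathsf E}
\newcommand{\sa}{\mathsf a}
\newcommand{\ep}{\epsilon}
\newcommand{\bz}{{\bar z}}
\newcommand{\bt}{{\bar t}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[Shear-thickening fluids: blow-up below $11/5$]{Shear-thickening fluids under smooth forcing: blow-up below the exponent $11/5$}
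\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the three-dimensional generalised Navier--Stokes equations with viscous stress $\mu(1+|Dv|^2)^{(p-2)/2}Dv$. Global strong solutions are known to exist for $p\ge\frac{11}5$. For every $2<p<\frac{11}5$ we construct a smooth, compactly supported force under which a fluid initially at rest reaches infinite velocity in finite time. Hence Ladyzhenskaya's exponent $\frac{11}5$ is the exact threshold for global strong solvability in the shear-thickening range.
\end{abstract}

\subjclass[2020]{35B44, 35Q35, 76A05, 76D03}
\keywords{Generalised Newtonian fluids, electro-rheological fluids, strong solutions, blow-up}
\maketitle

\section{Introduction}

Many suspensions change their viscosity when they are sheared, and in electro-rheological fluids this response can be tuned by an electric field. In the model of Rajagopal and R\r{u}\v{z}i\v{c}ka \cite{RR} the isotropic part of the viscous stress is
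\begin{equation}\label{law}
S(D)=\mu(1+|D|^2)^{\frac{p-2}2}D,\qquad \mu>0.
\end{equation}
The velocity $v$ and the pressure $\pi$ of an incompressible fluid with this stress satisfy
\begin{equation}\label{eq}
\partial_tv+\Div(v\otimes v)+\nabla\pi=\Div S(Dv)+f,\qquad \Div v=0,
\end{equation}
where $Dv=\frac12(\nabla v+\nabla v^T)$ and $f$ is a body force. We work on the torus $\TT^3$.

Ladyzhenskaya \cite{La} proposed laws of this kind with $p>2$ as a well-posed substitute for the Navier--Stokes equations. For $p\ge\frac{11}5$ the periodic problem does have global strong solutions, see \cite{MNR} and \cite[Chapter 5]{MNRR}. The same number limits the theory of time regularity and uniqueness \cite{BKP} and its stochastic counterpart \cite{LZ}. It is also the lower bound under which Breit and Gmeineder \cite[Theorem 2.7]{BG} obtain strong martingale solutions for a random exponent. Below it, strong solutions for large data are known for short times \cite{DR}, and distributional solutions are not unique \cite{BMS}. Scaling explains why the estimates stop there, since the energy is critical exactly for $p=\frac{11}5$. It does not tell whether solutions break down for smaller $p$.

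For $p=2$, blow-up under a smooth force was recently obtained by OpenAI \cite{OAI}; see Lei and Ren \cite{LR1,LR2,LR3} for a reconstruction and a simplified proof. That vortex collapses at almost the parabolic rate. Mishra \cite{Mi} points out that Ladyzhenskaya's law with $p=4$ removes the singularity, by the classical theory. We are not aware of a singular solution with smooth data for any $p>2$.

Our main result, Theorem \ref{thm:main}, gives such a solution whenever
\[
2<p<\tfrac{11}5 .
\]
We use the architecture of \cite{OAI,LR1,LR2}. A slender self-similar vortex solves the equations up to a stress which lies in a certain cone. This stress is supplied by short waves, which grow from negligible seeds through the instability of \cite{LS,LH} and are then damped by viscosity. The cone condition, its relaxation by modifying the shear, the matching of radial moments and the auxiliary torus that separates the waves also come from these works. We use none of their results, however, and three new ingredients are needed.
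\begin{itemize}
\item As $p\uparrow\frac{11}5$ the vortex has to concentrate its energy almost without loss. We construct profiles for all exponents up to the energy-critical one. Small axisymmetric waves move momentum and energy radially at no cost, in the spirit of \cite{EP}, and a very thin inner vortex carries energy along the axis.
\item The leading shear vanishes on the axis, so the rescaled viscosity degenerates there. We solve the equations near the axis in an adapted class of symbols.
\item The waves change the viscosity at leading order, so that each of them obeys a quasilinear parabolic system. We make its nonlinear phase so short that Gronwall's inequality costs less than any power of the small parameter.
\end{itemize}

Section \ref{sec:frame} contains the statements and the similarity variables. The flow near the axis is the subject of Section \ref{sec:core}, and the profile is built in Section \ref{sec:profile}. In Section \ref{sec:pulses} we study the waves. The last section removes the remaining errors and completes the proof.

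\section{Framework and Main Results}\label{sec:frame}

\subsection{Weak and strong solutions}
\begin{definition}
A \emph{weak solution} to \eqref{law}--\eqref{eq} on $(0,T)$ is a distributional solution $v\in C_w([0,T];L^2)\cap L^p(0,T;W^{1,p})$ which satisfies the energy inequality from time $0$. It is \emph{strong} if also $v\in L^\infty(0,T;W^{1,2})\cap L^2(0,T;W^{2,2})$.
\end{definition}

\begin{theorem}[Blow-up]\label{thm:main}
Let $2<p<\frac{11}5$, $\mu>0$ and $0<h<\frac{11-5p}{5p-4}$. Let $\mathcal U\subset(0,\infty)\times\TT^3$ be an open neighbourhood of a point $(t_*,x_*)$. There are $f\in C_c^\infty(\mathcal U;\R^3)$ and a smooth solution $(v,\pi)$ to \eqref{law}--\eqref{eq} on $[0,t_*)\times\TT^3$ which vanishes outside $\mathcal U$ and satisfies, with some $c>0$,
\[
|v(t,x_*)|\ge c\,(t_*-t)^{-\frac{p-1+ph}2},\qquad \|\nabla v(t)\|_{L^2}\to\infty\qquad\text{as }t\uparrow t_* .
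\]
\end{theorem}

\begin{corollary}[Sharp threshold]\label{cor}
Let $p>2$. System \eqref{law}--\eqref{eq} has a global strong solution for every smooth solenoidal initial velocity and every smooth force if and only if $p\ge\frac{11}5$.
\end{corollary}

\begin{remark}
The solution has small support. It therefore also solves the electro-rheological system for any variable exponent $p(t,x)$ which equals a constant from $(2,\frac{11}5)$ on $\mathcal U$. We use the smoothness of \eqref{law} at $D=0$, so the variant $(1+|D|)^{p-2}D$ adopted in \cite{BG} is not covered. We make no claim for $f=0$ or for $p\le2$.
\end{remark}

\subsection{Similarity setup}
We move $(t_*,x_*)$ to the origin, use cylindrical coordinates $(r,\theta,z)$ and put $y=r^2/2$, $\tau=-t\ge0$. Define
\begin{equation}\label{exp}
2\beta=1-(p-2)(1+h),\qquad\gamma=\beta-h,\qquad d=2\beta+3\gamma-2,\qquad a=\frac{1-\beta-\gamma}{2\beta}.
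\end{equation}
The vortex will have radius $\tau^\beta$, length $\tau^\gamma$, speed $\tau^{\gamma-1}$ and energy $\tau^d$. The assumption on $h$ says that $d>0$. It follows that $\frac13<\gamma<\beta<\frac12$ and $a,d\in(0,1)$.

A function has \emph{degree} $k$ if $f(2^{2\beta}y,2^\gamma z,2t)=2^kf(y,z,t)$. Functions of $(z,t)$ are always smooth on $\{t\le0\}\setminus\{0\}$, a set which is compact modulo this dilation. The equation $\tau/q+z^2/q^{2\gamma}=1$ defines such a function $q>0$ of degree one, with $q_t<0$ and with $zq_z>0$ for $z\neq0$. The size of a function of given degree is measured on $\{1\le q\le2\}$. We write $Y=y/y_0$, where $y_0(z,t)>0$ has degree $2\beta$ and is fixed in Section \ref{sec:profile}. Radial intervals always refer to $Y$.

At a dyadic \emph{scale} $\rho$ we use the units $\rho^\beta$ for length, $\rho^{\gamma-1}$ for velocity and $\rho^{1+h}$ for time, and set
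\[
\ep=\rho^h,\qquad\bz=\ep z,\qquad\bt=\ep t,\qquad\nu_0=2^{-p/2}\mu .
\]
We call $(y,\bz,\bt)$ the slow variables. By \eqref{exp}, the viscous stress in these units is $\ep S_{\ep\rho}(Du)$, where $S_\varepsilon(D)=2\nu_0(2\varepsilon^2+2|D|^2)^{(p-2)/2}D$.

An axisymmetric solenoidal field has the form $(\ep r\mathsf s,r\Omega,w)$ with $w=\psi_y$ and $\mathsf s=-\psi_\bz/2y$. Let $\Gamma=2y\Omega$. With an axisymmetric stress $\ep\bS$, the residual of the momentum equation is $(r\cR_r,\ep\cR_\theta/r,\ep\cR_z)$, where
\begin{equation}\label{res}
\begin{aligned}
\cR_\theta&=\Gamma_\bt+\partial_\bz(w\Gamma-\ep r\bS_{\theta z})-\partial_y(\psi_\bz\Gamma+r^2\bS_{r\theta}),\\
\cR_z&=w_\bt+\partial_\bz(w^2+\pi-\ep\bS_{zz})-\partial_y(\psi_\bz w+r\bS_{rz}),\\
\cR_r&=\pi_y-\Omega^2+\ep^2(\mathsf s_\bt+w\mathsf s_\bz+2y\mathsf s\mathsf s_y+\mathsf s^2)
-\ep\Big(\partial_y\bS_{rr}+\frac{\bS_{rr}-\bS_{\theta\theta}}{2y}+\frac{\ep}{r}\partial_\bz\bS_{rz}\Big).
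\end{aligned}
\end{equation}

\subsection{Admissible profiles}
A \emph{profile} is a pair $(\Omega,w)$ of degrees $(-1-h,\gamma-1)$, smooth on $\{y>0,\ t\le0\}$ and bounded near the axis for $(z,t)\ne0$, with $\Omega>0>\Omega_y$. It is the same function of the slow variables at every scale, so we omit the bars when discussing profiles. Put $\psi=\int_0^yw$, $P=-\int_y^\infty\Omega^2$ and
\begin{equation}\label{JF}
\begin{gathered}
J=\partial_t\!\int_0^y\!\Gamma+\partial_z\!\int_0^y\!w\Gamma-\psi_z\Gamma,\qquad
F=\psi_t+\partial_z\Big(\int_0^y(w^2-y\Omega^2)+yP\Big)-\psi_zw,\\
g=(g_\theta,g_z)=(2y\Omega_y,rw_y),\qquad I=(J/r^2,F/r),\qquad T=I-\nu_0|g|^{p-2}g .
\end{gathered}
\end{equation}
For $\ep=0$ and $\pi=P$ we get $\cR_\theta=\partial_y(r^2T_\theta)$, $\cR_z=\partial_y(rT_z)$ and $\cR_r=0$. So $T$ is the stress which the waves must supply. With $E=w^2/2+y\Omega^2$ and $H=E+P$, differentiation gives the energy identity
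\begin{equation}\label{energy}
\cD:=I\cdot g=J\Omega_y+Fw_y=\partial_y(J\Omega+Fw+\psi_zH)-E_t-(wH)_z .
\end{equation}
Let $\hat g=g/|g|$ and $\varpi=-2\Omega\hat g_\theta$, and let $T_\parallel,T_\perp$ be the components of $T$ along $\hat g,\hat g^\perp$.

\begin{definition}
The triple $(\Omega,g,I)$ is \emph{admissible} if
\[
0<\varpi<|g|\quad\text{and}\quad|T_\perp|<\eta T_\parallel,\qquad\text{where }\eta=\Big(\frac\varpi{|g|-\varpi}\Big)^{1/2}.
\]
It is \emph{weakly admissible} if $(\Omega,\lambda g,I)$ is admissible for some $\lambda\ge1$ and
\begin{equation}\label{weak}
\cD>\nu_0(2\Omega)^{p-1}|g_\theta| .
\end{equation}
It is \emph{stable} if $|g|<\varpi$, that is, if $w_y^2<-\Omega_y\Gamma_y$.
\end{definition}

These conditions are open. Since $\varpi\le2\Omega$, inequality \eqref{weak} implies $I\cdot\hat g>\nu_0\varpi^{p-1}$, so $(\Omega,\lambda g,I)$ is admissible when $\lambda|g|$ is slightly larger than $\varpi$. Hence \emph{a stable triple is weakly admissible as soon as \eqref{weak} holds}. For $\nu_0=0$, any triple with $g_\theta<0$ is weakly admissible if
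\begin{equation}\label{parab}
I\cdot g>0\qquad\text{and}\qquad(g_\theta I_z-g_zI_\theta)^2<2\Omega|g_\theta||I|^2 .
\end{equation}
In terms of the swirl velocity $V=r\Omega$, stability reads $|(rV_r,rw_r)|<V$.

\section{The viscous core}\label{sec:core}

Functions $w_0,\Omega_0,P_0$ of $(z,t)$ of degrees $\gamma-1$, $-1-h$, $2\gamma-2$ are \emph{regular axis data} if $\Omega_0>0$,
\begin{equation}\label{axis}
f_0:=\partial_tw_0+w_0\partial_zw_0+\partial_zP_0>0,\qquad j_0:=\partial_t\Omega_0+w_0\partial_z\Omega_0-\Omega_0\partial_zw_0<0,
\end{equation}
and, for all multi-indices $\alpha$ and all $b\in(0,1)$,
\begin{equation}\label{tame}
|\partial^\alpha\partial_zw_0|\le C_{\alpha,b}|\partial_zw_0|^{1-b}.
\end{equation}
The strain $\partial_zw_0$ has to vanish somewhere, and \eqref{tame} keeps the viscosity on the axis slowly varying near its zeros. We put $m=\frac{p-2}{2p-2}\in(0,\frac12)$.

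\begin{lemma}\label{lem:core}
Given regular axis data, there are two axisymmetric flows $(\Omega^\lambda,w^\lambda,\pi^\lambda)$, $\lambda=0,1$, defined for small $Y$ and $q$, which take these values on the axis. At scale $\rho\asymp q$ they have the following properties.
\begin{itemize}
\item[(a)] The flow with $\lambda=1$ is smooth up to the axis. With $\bS=S_{\ep\rho}(Du)$ it has $\cR_r=0$, and all derivatives of $\cR_\theta/y$ and $\cR_z$ are $O((y+\ep)^n)$ for every $n$.
\item[(b)] The flow with $\lambda=0$ has the degrees of a profile, and $\pi^0_y=(\Omega^0)^2$. Its stress $T$, computed with $P=\pi^0$, vanishes to infinite order at $y=0$. For some $c(z,t)>0$ we have $(\Omega^0_y,w^0_y)=c\,y^{-m}\big((j_0/4,f_0/2)+o(1)\big)$, also after applying $\partial_z,\partial_t,y\partial_y$.
\item[(c)] The difference of the two flows is $O(\ep y^{-3/4})$, also after applying $\partial_\bz,\partial_\bt,y\partial_y$ any number of times.
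\end{itemize}
\end{lemma}

\begin{proof}
We replace $\ep$ by $\varepsilon=\lambda\ep$, $0\le\lambda\le1$, in \eqref{res}, in $Du$ and in $S_{\ep\rho}$. Let
\[
\mathsf d^2=2\varepsilon^2\rho^2+3\varepsilon^2(\partial_\bz w_0)^2,\qquad\mathsf y=y+\mathsf d^{2p-2}.
\]
We write $u\in\cS^k$ if, for small $\mathsf y$ and all $i,\alpha$ and $b>0$,
\[
|(\mathsf y\partial_y)^i\partial^\alpha_{\bz,\bt}u|\le C\mathsf y^{k-b},\qquad|(\mathsf y\partial_y)^i\partial^\alpha_{\bz,\bt}\partial_\lambda u|\le C\ep\,\mathsf y^{k-1/2-b}.
\]
Orders add under multiplication. Since $\mathsf y(sy)\ge s\,\mathsf y(y)$ for $s\le1$, the averages $\int_0^1s^nu(sy)\,ds$ preserve $\cS^k$ for $k>-\frac12$. We have $\mathsf d\le\mathsf y^{1/2-m}$, so \eqref{tame} gives $\mathsf y\in\cS^1$ and $\varepsilon\rho,\ \varepsilon\partial_\bz w_0\in\cS^{1/2-m}$. Moreover $\varepsilon\le(\varepsilon\rho)^{h/(1+h)}$, so $\varepsilon\in\cS^{c_0}$ for some $c_0\in(0,\frac12)$.

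The unknown is $\mathsf g=(\Omega_y,w_y)\in\cS^{-m}$. Integration from the axis gives $\Omega,w,\mathsf s$, which differ from their axis values by elements of $\cS^{1-m}$. We have $\bS=2\nu Du$, where
\[
(\nu/\nu_0)^{\frac2{p-2}}=2\varepsilon^2\rho^2+4y^2\Omega_y^2+2y(w_y+\varepsilon^2\mathsf s_\bz)^2+2\varepsilon^2\big(y\Omega_\bz^2+\mathsf s^2+(\mathsf s+w_\bz)^2+w_\bz^2\big).
\]
The right-hand side equals $\mathsf d^2+2yw_y^2\in\cS^{1-2m}$ modulo $\cS^{1-2m+c_0}$. We define $\pi$ by $\cR_r=0$ and $\pi|_{y=0}=P_0$, noting that $\bS_{rr}-\bS_{\theta\theta}=4\nu\varepsilon y\mathsf s_y$. We integrate the other two equations from the axis and divide them by $4y^2$ and $2y$. They become
\begin{equation}\label{model}
\nu_0(\mathsf d^2+2yw_y^2)^{\frac{p-2}2}\,\mathsf g=(j_0/4,f_0/2)+\mathcal N(\mathsf g).
\end{equation}
Every term of $\mathcal N$ contains the lower-order part of $\nu$, or a factor $\varepsilon$, or an increment from the axis. Thus, as long as $w_y\asymp\mathsf y^{-m}$, we have $\mathcal N\in\cS^{c_0}$, and changing $\mathsf g$ by $\cS^{k-m}$, $k>0$, changes $\mathcal N$ by $\cS^{k+c_0}$.

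For $\mathcal N=0$, equation \eqref{model} has a unique solution. It is smooth and quasi-homogeneous in $(\mathsf d^2,y)\neq0$, so it lies in $\cS^{-m}$, and $w_y\asymp\mathsf y^{-m}$ because $f_0>0$. At this solution the Jacobian of the left-hand side is triangular, lies in $\cS^m$ and has diagonal entries $\asymp\mathsf y^m$. A Newton step therefore turns an error in $\cS^k$, $k\ge c_0$, into an error in $\cS^{k+c_0}$, by a correction in $\cS^{k-m}$.

We sum the corrections as in Borel's lemma, with cut-offs in $\mathsf y$ (computed with $\rho=q$). This solves \eqref{model} modulo $\bigcap_k\cS^k$, and the construction does not depend on the choice of units. Taking $\lambda=1$ and $\lambda=0$ gives (a) and (b). Integration in $\lambda$ gives (c).
\end{proof}

We need a small stress of definite sign near the axis. To create it we subtract from $\psi$ the \emph{bias}
\begin{equation}\label{bias}
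\psi^b=q^{\gamma-1}y_0Y^K,
\end{equation}
where $K=K(p)$ is a large number fixed in Section \ref{ssec:real}. This changes $F$ by $O(y^2\psi^b_{yy})$ and $J$ by $O(y^3\psi^b_{yy})$. The change of the viscous term is larger, and for small $y$ we obtain
\begin{equation}\label{near}
T_\parallel\asymp y^{m+1/2}\psi^b_{yy},\quad|T_\perp|\le Cy^{1/2}T_\parallel,\quad|g|\asymp y^{1/2-m},\quad\varpi\asymp y^{1/2},\quad\eta\asymp y^{m/2}.
\end{equation}
So the biased core with $\lambda=0$ is admissible for small $Y$. By (b), it also satisfies \eqref{weak} there if
\begin{equation}\label{smallnu}
f_0^2>\nu_0(2\Omega_0)^{p-1}|j_0| .
\end{equation}

\begin{lemma}\label{lem:axis}
For every $C$ there are regular axis data with $P_0\le-Cq^{2\gamma-2}$.
\end{lemma}

\begin{proof}
Write $q^{\gamma-1}=\tau^{\gamma-1}W^0(x)$ with $x=z/\tau^\gamma$. The function $\gamma x+W^0$ has a single zero $x_0<0$. We choose $W>0$ uniformly close to $W^0$ such that $W-W^0$ has compact support and integral zero, $xW'<0$ for $x\ne0$, and
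\[
W(x_0)=W^0(x_0),\qquad W'(x_0)>1+h,\qquad|W'|=e^{-1/|x|}\ \text{near }0 .
\]
Then $w_0=\tau^{\gamma-1}W(x)$ satisfies \eqref{tame}. Set $P_0=-w_0^2/2-\partial_t\int_{-\infty}^z(w_0-q^{\gamma-1})$. The last term is small, so $P_0<0$, and $f_0=\partial_tq^{\gamma-1}>0$.

Choose $\Xi(x)$ such that $\Xi'$ has the sign of $x-x_0$ and $\Xi=-|x|^{-1/\gamma}=t|z|^{-1/\gamma}$ for large $|x|$. Then $(\partial_t+w_0\partial_z)\Xi=\Xi'(\gamma x+W)/\tau$ is positive off the curve $x=x_0$, including at $t=0$. Let $\Omega_0=q^{-1-h}e^{-n\Xi}$. On that curve $j_0/\Omega_0=(1+h-W'(x_0))/\tau<0$. By compactness $j_0<0$ everywhere if $n$ is large.

Finally, $(Mw_0,\Omega_0,M^2P_0)(z/M,t)$ are regular axis data as well, and $q(z/M,t)\le q(z,t)$ for $M\ge1$. We take $M$ large.
\end{proof}

\section{Construction of the profile}\label{sec:profile}

\begin{theorem}\label{thm:profile}
There is a profile which is admissible at every point of $\{y>0,\ t\le0\}$ and has the following form. For $Y\le Y_c$, with some $Y_c>0$, it is the biased core with $\lambda=0$ for some regular axis data, and $P=\pi^0$. For $Y\ge3$ we have $w=0$ and $\Gamma=c_1y^{-a}-c_2\tau y^{-a-1/(2\beta)}$ with constants $c_1,c_2>0$.
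\end{theorem}

\subsection{A reference profile and its moments}
Let $\mathcal H=zq^{3\beta+\gamma-1}$, so that $\mathcal H_z>0$, and define $y_0$ by $(\frac1{1-a}-\frac7{12})y_0^{1-a}=\mathcal H_z$. Let $G=Y(3-Y)/2$ for $Y\le1$ and $G=Y^{-a}$ for $Y\ge1$. We need a smooth function $W$ supported in $[0,\frac12)$ with
\begin{equation}\label{W}
\int W=\int WG=0,\qquad\int W^2=\int_0^\infty\frac{G^2}{4Y}.
\end{equation}
We start from a thin jet $c\,b^{-1/2}\phi(Y/b)$, where $\phi=1$ on $[0,1]$, $\phi'<0$ on $(1,2)$ and $\phi=0$ on $[2,\infty)$. Two bumps of size $O(b^{1/2})$ in $(\frac14,\frac12)$ and the choice of $c$ give \eqref{W}. We also include a tiny bump, so that $W$ is constant on part of an interval $I_0\Subset(0,b)$ but not on all of it. The reference profile is
\[
\Gamma=y_0^{-a}G(Y),\qquad w=y_0^{-a-1/2}W(Y).
\]
It has $\Gamma_y>0$ on $[0,1)$. For small $b$ there is an interval $[Y_1,Y_2]\subset(b,2b)$ on which $w_y<0$, such that the profile is stable on $[0,Y_1]\cup[Y_2,1)$. We fix intervals $K_i,K_i'$ on which $w_y=0$, in the order
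\[
I_0<K_1'<K_1<[Y_1,Y_2]<K_2<K_2'<\tfrac14 .
\]

Consider the moments
\[
(M_1,\dots,M_6)=\int(w,\ \Gamma,\ w\Gamma,\ w^2-y\Omega^2,\ \Omega^2,\ E)\,dy .
\]
By \eqref{JF}, a modification on a bounded interval which preserves $M_1,\dots,M_4$ leaves $\psi,P,J,F$ unchanged to the right of this interval. The same is true if $(M_2,M_3)$ changes by a pair of the form $(-\mathsf h_z,\mathsf h_t)$. If $M_5$ is preserved too, nothing changes to the left of the interval either.

\begin{lemma}\label{lem:mom}
Let $(\Omega,w)$ be uniformly close to the reference profile on $I_0$. Any small increments $\Delta(z,t)$ of the six moments can be produced by adding a combination of six fixed bumps supported in $I_0$. Its coefficients $\mathsf c$ are smooth and satisfy
\[
|\mathsf c|\le C|\Delta|,\qquad|\partial\mathsf c|\le C|\partial\Delta|+C|\Delta|\big(1+\|\partial(\Omega,w)\|_{L^\infty(I_0)}\big)\qquad\text{for }\partial\in\{\partial_z,\partial_t\}.
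\]
\end{lemma}

\begin{proof}
The gradients of the moments with respect to $(w,\Omega)$ are $(1,0)$, $(0,2y)$, $(\Gamma,2yw)$, $(2w,-2y\Omega)$, $(0,2\Omega)$ and $(w,2y\Omega)$. For the reference profile, $1,\Gamma,w$ are linearly independent on $I_0$, and so are $y,y\Omega,\Omega$. Hence the six gradients are independent. We multiply them by a cut-off to obtain the bumps and apply the implicit function theorem.
\end{proof}

By homogeneity the lemma also holds near any positive multiple of the reference profile. All later changes on $I_0$ can be made uniformly small, so it remains available throughout.

\subsection{Transport by axisymmetric waves}
Fix $Y_3<1$ and a profile with $\Gamma_y>0$ on $(0,Y_3]$. On a band $\{q_0<q<2q_0\}$ choose a constant $c$ with $\tilde w=w+c\ge1$. For fixed $(z,t)$ we consider the linear system
\begin{equation}\label{lin}
\begin{aligned}
\tilde w\Gamma'-\Gamma_y\psi'&=\mathsf j_y+s_1,&\tilde w\psi'_y-w_y\psi'+P'&=\mathsf f_y+s_2,\\
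P'_y-\Omega\Gamma'/y&=s_3,&\Omega_y\mathsf j+w_y\mathsf f&=s_4,
\end{aligned}
\end{equation}
in which primes denote perturbations. Once $\mathsf f$ is chosen, it reduces to an ordinary differential equation for $(\psi',P')$.

Suppose that $w_y=0$ on an interval $K_0$ and that all $s_i$ vanish. On $K_0$ the function $\phi=\psi'-\mathsf f/\tilde w$ satisfies $P'=-\tilde w\phi_y$ and $y\tilde wP'_y=\Omega\Gamma_y(\phi+\mathsf f/\tilde w)$. So $\phi$ can be prescribed at will, and any Cauchy data at one end of $K_0$ can be joined to zero at the other end by some $\mathsf f\in C_c^\infty(K_0)$. We call an interval with the latter property a \emph{control interval}.

Two functions $\mathsf f$ suffice for this. The resulting $2\times2$ matrix depends continuously on $(\Omega,w,\Omega_y,w_y)$ in the uniform norm, as one sees by integrating $\mathsf j_y$ and $\mathsf f_y$ by parts. Hence, for fixed $c$, control intervals persist under perturbations that are small in this norm, which we call the $C^1_y$ norm. Given a control interval and compactly supported sources, we can solve \eqref{lin} from both sides and join the solutions in $K_0$. The result is supported in the convex hull of $K_0$ and the sources, and $\mathsf f$ is supported in $K_0$.

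\begin{lemma}\label{lem:wave}
Let $(\psi',\Gamma',P',\mathsf j,\mathsf f)$ be a linear combination of $\cos\varphi$ and $\sin\varphi$ which solves \eqref{lin} without sources. Assume that it has compact support in $(0,Y_3)$ and that $\mathsf j=\mathsf f=0$ on $[Y_1,Y_2]$. With $\av\cdot$ the mean over $\varphi$, put
\[
\bar J=-\av{\psi'_\varphi\Gamma'},\qquad\bar F=-\av{\psi'_\varphi\psi'_y},\qquad\mathsf G=\av{\mathsf j_\varphi\Gamma'/2y+\mathsf f_\varphi\psi'_y+\psi'_\varphi P'} .
\]
Let $K_0\Subset(0,Y_3)\setminus[Y_1,Y_2]$ be a control interval and $\chi(z,t)$ a cut-off supported in the band. Then there are arbitrarily small $C^1_y$ perturbations of the profile with the following effect on the band, up to uniformly small errors:
\begin{itemize}
\item[(a)] $\cD$ changes by $\chi^2\mathsf G_y$;
\item[(b)] on $[Y_1,Y_2]$ the pair $(J,F)$ changes by $\chi^2(\bar J,\bar F)$.
\end{itemize}
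They are supported in the union of $I_0$ with the convex hull of $K_0$ and the given support. To the left and to the right of this union, $P$, $J$ and $F$ are unchanged.
\end{lemma}

\begin{proof}
For a loop $(\psi,\Gamma)(\varphi,y)$ with pressure $P=-\int_y^\infty\Omega^2$, let
\[
\mathsf J=\partial_\varphi\int_0^y\tilde w\Gamma-\psi_\varphi\Gamma,\qquad\mathsf F=\partial_\varphi\int_0^y(\tilde ww+P)-\psi_\varphi w,\qquad\mathsf D=\mathsf J\Omega_y+\mathsf Fw_y .
\]
We take the loop $(\psi,\Gamma)+\alpha(\psi',\Gamma')+\alpha^2(\psi'',\Gamma'')$, where the last term is a second harmonic in $\varphi$. By \eqref{lin}, at order $\alpha$ we have $(\mathsf J,\mathsf F)=(\mathsf j_\varphi,\mathsf f_\varphi)$ and $\mathsf D=0$.

At order $\alpha^2$, the second harmonics of $\psi,\Gamma,P,\partial_\varphi^{-1}\mathsf J,\partial_\varphi^{-1}\mathsf F$ are related by the first three equations of \eqref{lin}, with sources quadratic in the given solution. The second harmonic of $\mathsf D$ vanishes if the fourth equation holds, with a quadratic source $s_4$ that is zero on $[Y_1,Y_2]$. We solve this system using $K_0$. Then $(\mathsf J,\mathsf F)=\alpha^2(\bar J,\bar F)+O(\alpha^3)$ on $[Y_1,Y_2]$. The identity \eqref{energy}, with $(\partial_t,\partial_z)=(c,1)\partial_\varphi$, gives everywhere
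\[
\mathsf D=\partial_y\av{\mathsf J\Omega+\mathsf Fw+\psi_\varphi H}+O(\alpha^3)=\alpha^2\mathsf G_y+O(\alpha^3).
\]

Now insert $\alpha=n^{-1/2}\chi$ and $\varphi=n(z+ct)$, and extend by dilation. The new $(J,F)$ is the old one plus $n(\mathsf J,\mathsf F)+O(n^{-1/2})$. This proves (a) and (b) with errors $O(n^{-1/2})$.

It remains to restore the moments. All solutions of \eqref{lin} used here have compact support. Hence the changes of $M_1$, $M_3+cM_2$, $M_4$ and $M_5$ are $O(\alpha^2)$, and their oscillating parts are $O(\alpha^3)$. The change $\Delta_2$ of $M_2$ has mean zero, and we put $\mathsf h=-n^{-1}\partial_\varphi^{-1}\Delta_2$. After subtracting $(-\mathsf h_z,\mathsf h_t)$ from the change of $(M_2,M_3)$, all five defects are $O(n^{-1})$, with first derivatives $O(n^{-1/2})$. Lemma \ref{lem:mom} removes them and changes $J,F,\cD$ by $O(n^{-1/2})$.
\end{proof}

There are two cut-offs whose squares, together with their dilates, sum to one. Applying the lemma twice, we may thus take $\chi^2=1$ in (a) and (b).

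\subsection{Proof of Theorem \ref{thm:profile}}
In Steps 1--4 we work with $\nu_0=0$.

\emph{Step 1: the exterior.} Multiply the reference profile by a large constant $c_1$. Add to $\Gamma$ the term $\partial_y(\tau y^{\varkappa})$, $\varkappa=1-a-\frac1{2\beta}<0$, multiplied by a cut-off that vanishes for $Y\le\frac12$ and equals one for $Y\ge\frac34$. We want, for $Y\ge1$,
\[
\psi=0,\qquad\int_0^y\Gamma=\frac{c_1y^{1-a}}{1-a}+\tau y^\varkappa-c_1\mathcal H_z,\qquad\int_0^yw\Gamma=c_1\mathcal H_t,\qquad\int_0^\infty(w^2-y\Omega^2)=0 .
\]
By \eqref{W} and the choice of $y_0$, these identities hold up to relative errors $O(1/c_1)$, which Lemma \ref{lem:mom} removes. Then $J=-y^\varkappa$ and $F=0$ for $Y\ge1$.

Next we mollify the corner of $G/Y$ at $Y=1$ and restore the moments. This changes $J$ and $F$ arbitrarily little and keeps $\Omega_y$ between two negative constants near $Y=1$. Hence \eqref{parab} holds for $Y\ge Y_3$, with some $Y_3<1$, and the profile is stable on $[0,Y_1]\cup[Y_2,Y_3]$. For $Y\ge2$ we have $\Gamma_y<0$, and the profile is admissible.

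\emph{Step 2: the edge of the jet.} On $[Y_1,Y_2]$ the solutions of \eqref{lin} with $\mathsf j=\mathsf f=s_i=0$ are
\[
\psi'=-\tilde w\phi,\qquad\Gamma'=-\Gamma_y\phi,\qquad P'=\tilde w^2\phi_y,\qquad\text{where }(\tilde w^2\phi_y)_y+\Omega\Gamma_y\phi/y=0 .
\]
For these we find $\bar J=0$, $\bar F=-\tilde w^2\av{\phi_\varphi\phi_y}$ and $\mathsf G=\tilde w\bar F$. Here $\bar F$ is a Wronskian, so it is independent of $y$ and can be prescribed. We take it negative and very large, join the solution to zero in $K_1$ and $K_2$, and apply Lemma \ref{lem:wave}.

On $[Y_1,Y_2]$ the direction of $I$ is now close to $-e_z$. Since $w_y<0$ and $|g_\theta|<2\Omega$ there, \eqref{parab} holds. The integral of $\cD$ over $[Y_2,Y_3]$ increases by about $\tilde w|\bar F|$, so it becomes positive. We still have $w_y=0$ on $K_1'$ and $K_2'$.

\emph{Step 3: the energy supply.} This is where $d>0$ is needed. At present $\int_{Y\le Y_1}\cD\,dy\ge-C_1q^{d-\gamma-1}$ for some constant $C_1$. We shall make this integral positive without changing anything for $Y\ge Y_1$.

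By Lemma \ref{lem:mom} we keep $M_1,\dots,M_5$ fixed and increase $M_6$ by
\[
\mathcal M=b\,q^{d-\gamma}\phi(n\tau/q),\qquad0\le\phi\in C_c^\infty(1,2),\quad\phi\neq0 .
\]
Both $\mathcal M$ and $\mathcal M_z$ are $O(b)$, uniformly in $n$. For a small fixed $b$, stability persists, and \eqref{energy} gives
\[
\int_{Y\le Y_1}\cD\,dy\ge-(C_1+1)q^{d-\gamma-1}-\mathcal M_t .
\]
Now $\int_\R\mathcal M\,dz=C_n\tau^d$ with $C_n\asymp bn^d$, whereas $\int_\R q^{d-\gamma-1}dz=C_2\tau^{d-1}$. We take $n$ so large that $C_3=dC_n/C_2>C_1+1$. The integrand of
\[
\mathcal Q=-\int_{-\infty}^z\big(C_3q^{d-\gamma-1}+\mathcal M_t\big)\,dz
\]
has total integral zero. Therefore $\mathcal Q$ is smooth up to $t=0$ for both signs of $z$, and it has degree $d-1$. By \eqref{energy}, it suffices to add $\mathcal Q$ to the flux $\int wH\,dy$ while changing $\int E\,dy$ very little. A thin vortex does this.

Let $V_*(r)$ satisfy $|rV_*'|\le V_*$, with $V_*=r$ near $0$, $V_*=1$ for $1\le\log r\le1+l$, and $rV_*$ constant for large $r$. Let $w_*$ decrease from $1$ to $0$ across this plateau, with $|rw_*'|\le2/l$. Consider the flow with swirl and axial velocity
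\begin{equation}\label{vortex}
\Lambda\big(\mathsf AV_*,\ \mathsf Bw_*\big)\big(r/(\sqrt s\,r_*)\big),\qquad2|\mathsf B|\le l\mathsf A,\quad1\le\Lambda\le s^{-1/3},
\end{equation}
where $\mathsf A,\mathsf B,r_*$ are functions of $(z,t)$ of degrees $\gamma-1,\gamma-1,\beta$. We multiply it by a fixed cut-off in $Y$ supported to the left of $I_0$, add it to the profile, and let $s\to0$.

Where the cut-off equals one, the sum is stable up to and including the axis, because $w_y^2\le(-\Omega_y)\Gamma_y$ defines a convex cone. Elsewhere the addition is $O(\Lambda\sqrt s)$ with all derivatives. By scaling, the integrals defining $M_1,\dots,M_4,M_6$ change by $O(\Lambda\sqrt s+\Lambda^2s|\log s|)=o(1)$, and $\int wH\,dy$ changes by
\[
\Lambda^3s\,r_*^2\big(c'\mathsf A^2\mathsf B+c''\mathsf B^3\big)+o(1),\qquad c'=\int w_*\big(V_*^2/2+P_*\big)\,dy .
\]
These estimates hold with all derivatives in $(z,t)$. Here $P_*$ is the pressure of $V_*$. The function $V_*^2/2+P_*$ is nondecreasing, tends to zero and is negative on the plateau, so $c'<0$.

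We take $l=1$, $\Lambda=s^{-1/3}$, $r_*=q^\beta$ and $\mathsf A$ a large multiple of $q^{\gamma-1}$. The implicit function theorem then gives a small $\mathsf B/\mathsf A$ for which the main term equals $\mathcal Q$. After restoring $M_1,\dots,M_4$ we have $\int_{Y\le Y_1}\cD\,dy>0$.

\emph{Step 4: the axis data.} Take data from Lemma \ref{lem:axis} with $P_0<P|_{y=0}$. We insert a second vortex \eqref{vortex}, now with $\Lambda=1$ and
\[
\mathsf A^2\int_0^\infty V_*^2\,\frac{dr}r=P|_{y=0}-P_0,\qquad\mathsf B=w_0-w|_{y=0},\qquad r_*=\mathsf A/\Omega_0 .
\]
Since $\mathsf A\asymp l^{-1/2}$, the constraint in \eqref{vortex} holds for large $l$. We restore $M_1,\dots,M_4$. The integral of $\cD$ changes by $o(1)$, and the new axis values are $w_0$, $s^{-1/2}(\Omega_0+o(1))$ and $P_0+o(1)$. For small $s$ these are regular axis data, which we call $w_0,\Omega_0,P_0$ again.

\emph{Step 5: viscosity and the core.} A radial dilation by a factor $\lambda$, at fixed velocity, multiplies $I$ by $\lambda$ and divides $\Omega$ and $g$ by $\lambda$. For all our conditions this is the same as dividing $\nu_0$ by $\lambda^p$. We dilate the profile, and $y_0$ with it, so much that the true $\nu_0$ acts as a small perturbation. Then \eqref{smallnu} holds, and the profile is weakly admissible on $[Y_1,Y_2]\cup[Y_3,\infty)$ and admissible for $Y\ge2$. Moreover
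\[
\cD^*=\cD-\nu_0(2\Omega)^{p-1}|g_\theta|
\]
has positive integrals over $[0,Y_1]$ and $[Y_2,Y_3]$.

On $(0,2Y_c]$, with $Y_c$ small, we replace the profile by the biased core. We continue it by prescribing the shear and integrating outwards, with the pressure normalised by $P|_{y=0}=P_0$.
\begin{itemize}
\item On a very thin interval $[2Y_c,Y_0]$ we multiply the shear of the core by a factor which decreases from one to a small constant. Since $\Omega$ and $I$ hardly change, weak admissibility is kept. If the constant is small, the state at $Y_0$ is stable.
\item On a second thin interval we interpolate to the old shear. For fixed $\Omega$ the stable shears form a disc, so stability is kept.
\item From there on the profile differs from the old one by functions of $(z,t)$ of size $O(Y_c^{1-m})$. We remove them by a fixed cut-off and restore $M_1,\dots,M_5$.
\end{itemize}
Because $M_5$ is restored, the two normalisations of $P$ agree. As $Y_c\to0$, the profile and its first derivatives in $(z,t)$ converge boundedly to the old ones, and $\psi_z,J,F$ are $O(Y_c)$ at $Y_0$. Also $|g|\le2\Omega$ at stable points. By \eqref{energy}, $\cD^*$ has a positive integral over $[Y_0,Y_1]$ if $Y_c$ is small.

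\emph{Step 6: spreading the dissipation.} On each of the stable intervals $[Y_0,Y_1]$ and $[Y_2,Y_3]$, the function $\cD^*$ has a positive integral and is positive at the ends. Hence $\cD^*+\partial_y(\phi_+^2-\phi_-^2)>0$ there, for suitable smooth $\phi_\pm$ supported in the interior.

In \eqref{lin} take $\mathsf f=n^{-1/2}\alpha_\pm\cos(\varphi\pm ny)$ with a compactly supported $\alpha_\pm$. Repeated integration by parts gives a solution with the same support, up to sources that are $O(n^{-10})$ in $C^2$. We remove these with the control interval $K_1'$ or $K_2'$. To leading order $\psi'=\mathsf f/\tilde w$ and $\Gamma'=\mathsf j_y/\tilde w$, with $\mathsf j=-w_y\mathsf f/\Omega_y$. The phases cancel in the mean, so
\[
\mathsf G=\pm\frac{\alpha_\pm^2}{2\tilde w}\Big(1+\frac{w_y^2}{2y\Omega_y^2}\Big)+O(n^{-1})\qquad\text{in }C^1 .
\]
We choose $\alpha_\pm$ so that the main term is $\pm\phi_\pm^2$. Finitely many applications of Lemma \ref{lem:wave}, with the speeds $c$ fixed beforehand, give $\cD^*>0$ on both intervals. The profile is now weakly admissible everywhere.

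\emph{Step 7: from weak admissibility to admissibility.} We use the loop lemma of convex integration, see \cite[Chapter 2]{Sp} and \cite{DMN}:
\begin{quote}
Let $X$ be a compact manifold, possibly with corners, and let $\mathcal V\subset X\times\R^2$ be open. Let $g,g_*\colon X\to\R^2$ be smooth and equal near a closed set $X_0$. Suppose that $g_*(x)\in\mathcal V_x$ and that $g(x)$ lies in the convex hull of the component of $\mathcal V_x$ containing $g_*(x)$. Then there is a smooth family of loops in $\mathcal V_x$ with means $g(x)$, which are constant near $X_0$.
\end{quote}
Let $X=\{Y_c\le Y\le3\}$ modulo dilation, let $X_0$ consist of the two ends, and let $\mathcal V_x$ be the set of $g'$ for which $(\Omega,g',I)$ is admissible. The admissible multiples of $g$ form an interval. A partition of unity therefore gives $g_*=\lambda g$ with $\lambda\ge1$, and $\lambda=1$ near $X_0$.

The unit vectors $e$ with $e_\theta<0$ which satisfy \eqref{weak} form an arc. It contains $\hat g$ and has $e_z$ or $-e_z$ as an end point. For each such $e$, the set $\mathcal V_x$ contains $\lambda e$ for $\lambda$ slightly above $2\Omega|e_\theta|$. So $0$ lies in the closure of the component of $g_*$, and $g$ lies in its convex hull.

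Let $\mathsf g(\varphi)$, $\varphi\in\R/\mathbb Z$, be the resulting loops of $(\Omega_y,w_y)$ minus their means. We add $n^{-1}y\,(\partial_\varphi^{-1}\mathsf g)(n\log y)$ to $(\Omega,w)$, where $2\beta n\log2$ is a large integer. The shear follows the loops up to $O(1/n)$. The phase does not depend on $(z,t)$, so $\Omega$ and $I$ change by $O(1/n)$, and so do the moments in $C^1$. Restoring $M_1,\dots,M_5$ finishes the proof.\qed

\section{Nonlinear pulses}\label{sec:pulses}

From now on every statement is made for sufficiently small scales.

\subsection{Function spaces and the background}
Let $\varrho\asymp q+y^{1/(2\beta)}$ be smooth and of degree one, with $\varrho=q$ for $Y\le1$. The region $\varrho\asymp\rho$ is described at scale $\rho$; there the slow variables are bounded and $y\asymp\min\{Y,1\}$. Put $L=\log(1/\ep)$.

A number is \emph{moderate} if it is $O(\ep^{-b})$ for every $b>0$. We write $u\in\mathsf w\,\cO(\ep^s)$ if each derivative of $u$ is bounded by a moderate multiple of $\mathsf w\ep^s$. Derivatives are taken in the slow variables and in the auxiliary variables introduced below. A function is \emph{flat} if it lies in $\cO(\ep^s)$ for all $s$.

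Let $\delta=\ep^{1/n(L)}$, regarded as a function of $\varrho$ through $\ep=\varrho^h$. We let $n(L)\le L^{1/8}$ tend to infinity so slowly that all derivatives of $\log\delta$ in $L$ are bounded and the residual in Lemma \ref{lem:core}(a) is flat on $\{Y\le3\delta\}$. This is possible by a diagonal argument. Thus
\begin{equation}\label{delta}
L^{7/8}\le\log(1/\delta)=o(L).
\end{equation}

Let $\Theta(s)$ vanish for $s\le1$, equal $e^{-1/(s-1)}$ just above $1$ and equal $s^K$ for $s\ge2$, with $\Theta''>0$ for $s>1$. Let $\zeta\ge0$ be a smooth nondecreasing function of $s=Y/\delta$, with $\zeta^2=\Theta$ up to slightly above $s=1$ and $\zeta=1$ for $s\ge2$. On the \emph{wave zone} $\{Y\ge\delta(1+L^{-2})\}$ we have $\zeta\in\zeta\cO(1)$, and $\zeta$ is flat for $Y\le\delta(1+2L^{-2})$. So any function with weight $\zeta$ can be cut off to the wave zone at a flat cost. We do this without comment, on stream functions and vector potentials, and we compute modulo flat functions.

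\begin{lemma}\label{lem:bg}
There is a smooth axisymmetric solenoidal flow $U$, equal to the core with $\lambda=1$ for $Y\le\delta$, whose residual is
\begin{equation}\label{bg}
\cR_\theta=\partial_y(r^2T_\theta)+\partial_\bz\sa_\theta,\qquad\cR_z=\partial_y(rT_z)+\partial_\bz\sa_z,\qquad\cR_r=\sa_r,
\end{equation}
with $T\in\zeta^2\cO(1)$ and $\sa\in\zeta^2\cO(\ep)$. It differs from the profile by $o(1)$. On the wave zone it lies in $\cO(1)$, the quantities $|g|,\varpi,\eta$ have the sizes given in \eqref{near}, and
\begin{equation}\label{cone}
c\zeta^2y^K\le T_\parallel\le Cy^{K-2},\qquad|T_\perp|\le\min\{(1-c)\eta,\ Cy^{1/2}\}\,T_\parallel .
\end{equation}
\end{lemma}

\begin{proof}
In \eqref{bias} replace $Y^K$ by $\delta^K\Theta(Y/\delta)$. This changes the profile only for $Y\le2\delta$. The moments change by $o(1)$ with all derivatives, and we restore $M_1,\dots,M_5$ by Lemma \ref{lem:mom}. For $Y\ge Y_c/2$ the result is uniformly admissible, by compactness.

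Next we add to $(\psi,\Omega,\pi)$ the difference of the two flows of Lemma \ref{lem:core}, cut off between $Y_c/2$ and $Y_c$. We restore $\int\Gamma\,dy$ by a bump of size $O(\ep)$. Compare \eqref{res} with its value for $\ep=0$ before this addition. The changes of $\Gamma$ and $w$ have integral zero, so their time derivatives contribute to $T$. By Lemma \ref{lem:core}(c), the change $u$ of an axial flux is $O(\ep y^{-3/4})$. We write it as $\partial_y(\chi\int_0^yu)+\sa$, with a cut-off $\chi$ equal to one for $Y\le Y_c$. This gives \eqref{bg}, and $T$ has changed by $\cO(\ep)$ for $Y\ge Y_c/2$.

For $Y\le Y_c/2$, the stress $T$ is obtained by integrating the residual from the axis. It is the sum of a part from the core and a part from the bias. The first is flat for $Y\le3\delta$, and we cut it off between $2\delta$ and $3\delta$; what remains is $O(y^n)$ for all $n$. The second lies in $\zeta^2\cO(1)$. It obeys \eqref{near}, because $\Theta+s\Theta'\le Cs^2\Theta''$ and the terms with $\ep$ contribute only $\zeta^2\cO(\ep)$. The bias also adds $\zeta^2\cO(\ep)$ to $\cR_r$.
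\end{proof}

Below, $\Omega,w,g,\varpi,\eta,T$ refer to this background.

\subsection{Separation of the pulses}
Let $s_*=\delta^{-n_1}$, where $n_1$ is a large fixed number. Cover $\{Y\ge\delta(1+2L^{-2})\}$ by \emph{patches} inside the wave zone. These are cubes in the slow variables of side $\delta^{n_2}$, $n_2\gg n_1$, with bounded overlap. Take cut-offs $\chi_j\in\cO(1)$ on the patches, with $\sum\chi_j^2=1$ on the covered set. On a patch, $\ep$, $\delta$ and $L$ denote the values at its scale. Each patch will carry four pulses.

The integer matrix $\mathsf N=\left(\begin{smallmatrix}k_1&2k_2\\k_2&k_1\end{smallmatrix}\right)$ has eigenvalues $\lambda_\pm=k_1\pm\sqrt2k_2$ and eigenvectors $e_\pm=(\pm\sqrt2,1)$. The pairs $(\lambda_+,\lambda_-)$ form a lattice, so we can arrange that $1<\lambda_-<\lambda_+$ and
\[
(1+h)\frac{\log\lambda_-}{\log\lambda_+}=2\beta+h\kappa\qquad\text{with }0<\kappa<\tfrac1{100}.
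\]
We let our functions depend on an extra variable $\vartheta\in\TT^2$, which in the end is set equal to $te_++ye_-$ in the original units. At scale $\rho$ we use the variable $\mathsf N^i\vartheta$. If $\partial_\pm$ denote its derivatives along $e_\pm$, the chain rule reads
\begin{equation}\label{chain}
\partial_t\to\ep\partial_\bt+\Pi^{-1}\partial_+,\qquad\partial_y\to\partial_y+N\partial_-,\qquad\Pi^{-1}=\lambda_+^i\rho^{1+h},\quad N=\lambda_-^i\rho^{2\beta}.
\end{equation}
Let $i=i(\rho)$ be maximal with $c_0\Pi\ge Ls_*$, where $c_0$ is a small constant. Then $\Pi\asymp Ls_*$ and $N=\ep^{-\kappa+o(1)}$. For overlapping scales the values of $i$ differ by at most some $i_0$, independent of $c_0$. All functions at scale $\rho$ will depend on $\vartheta$ through $\mathsf N^{i-i_0}\vartheta$. Since $\sqrt2$ is Diophantine, $\partial_\pm^{-1}$ preserve our classes on functions with mean zero in $\vartheta$.

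Colour the pulses with finitely many colours, so that pulses on intersecting patches have different colours. Choose points $\vartheta_c$ with $\mathsf N^k\vartheta_c\ne\vartheta_{c'}$ for $c\ne c'$ and $0\le k\le i_0$. A pulse of colour $c$ lives on the set
\[
\mathsf N^i\vartheta=\vartheta_c+\Pi^{-1}s\,e_++c_0\mathsf x\,e_-,\qquad\delta s_*\le s\le Ls_*,\quad0\le\mathsf x\le1 .
\]
For small $c_0$, different pulses have disjoint supports. We have $\partial_ts=1$ and $\partial_ys=\partial_t\mathsf x=0$. The mean in $\vartheta$ of a function on this set is $c_0'\Pi^{-1}\iint ds\,d\mathsf x$, with a constant $c_0'>0$.

\subsection{The pulse equation}
At the centre of a patch put $e_1=\hat g$, $e_2=\pm\hat g^\perp$ and
\[
R=L/y,\qquad\iota=L^{-1/4}y\sqrt{\varpi(|g|-\varpi)},\qquad\iota'=\iota/|g|,\qquad\hat k=\sqrt{1-\iota'^2}\,e_2-\iota'e_1 .
\]
Define $\ell,\eta_*>0$ by
\[
\iota\ell\eta_*=\varpi\sqrt{1-\iota'^2}-2\Omega\iota'\,e_2\cdot e_\theta,\qquad\iota\ell(\eta_*+\eta_*^{-1})=|g|\sqrt{1-\iota'^2}.
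\]
By \eqref{near} we have $\iota'=o(\varpi)$. Hence $\ell=(1+o(1))L^{1/4}/y$ and $\eta_*=(1+o(1))\eta$. Define $k_0>0$ by $\nu_0|g|^{p-2}k_0^2\iota^2s_*^3=\ell$. The phase of the pulse is
\[
\Phi=m_\theta\theta+m_zz-s(m_\theta\Omega+m_zw),\qquad m_\theta\in\mathbb Z,
\]
where $k=\ep^{1/2}(m_\theta/r,m_z)$ equals $k_0\hat k$ at the centre, up to the rounding of $m_\theta$. Then
\begin{equation}\label{eik}
\nabla\Phi=\ep^{-1/2}\xi+\cO(\ep^{1/2}),\qquad\xi=k-s(k\cdot g)e_r,\qquad(\partial_t+U\cdot\nabla)\Phi\in\cO(\ep^{1/2}).
\end{equation}
We treat $\Phi\in\R/2\pi\mathbb Z$ as a further independent variable, and $\av\cdot$ now denotes the mean over $\Phi$. To leading order, a wave $\ep^{1/2}b$ with $\xi\cdot b=0$, $\av b=0$ and pressure $\ep\pi_b$ solves
\begin{equation}\label{pulse}
\mathcal P(b,\pi_b):=\partial_sb+b_rg+2\Omega\,e_z\times b+\xi\,\partial_\Phi\pi_b-\partial_\Phi S_0(e_r\odot g+\xi\odot b_\Phi)\xi=0 .
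\end{equation}
Here $\odot$ is the symmetrised tensor product, and we use cylindrical components. The mean stress of the wave is the $(\theta,z)$ part of
\begin{equation}\label{stress}
\cT=\frac{c_0'}\Pi\int\big\langle-b_rb+\big(S_0(e_r\odot g+\xi\odot b_\Phi)-S_0(e_r\odot g)\big)e_r\big\rangle\,ds .
\end{equation}

Let $z_0$ be the length of the projection of $2(e_r\odot\hat g)\xi/|\xi|$ to $\xi^\perp$. Choose an orthonormal basis of $\xi^\perp$, close to $(e_1,e_2)$, whose first vector points along this projection. Let $B\in\R^2$ be the coordinates of $|\xi|b/|g|$, and let $\sigma=\log(s/s_*)\in[\log\delta,\log L]$. Projecting \eqref{pulse} to $\xi^\perp$ gives
\begin{equation}\label{B}
B_\sigma=\mathsf MB+\omega\,\partial_\Phi\Sigma(Z),\qquad Z=Z_0+B_\Phi,\quad\Sigma(Z)=\nu Z,\quad\nu=(1-z_0^2+|Z|^2)^{\frac{p-2}2},
\end{equation}
with $Z_0=(z_0,0)$ and $\omega=\nu_0|g|^{p-2}|\xi|^2s$. The viscosity never degenerates, because
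\begin{equation}\label{nondeg}
1-z_0^2\ge(\hat g^\perp\cdot\xi)^2/|\xi|^2\ge\delta^C .
\end{equation}

To find $\mathsf M$, let $b_{\rm t}$ be the $(\theta,z)$ part of $b$. We have $b_r=-k\cdot b_{\rm t}/\xi_r$. To leading order in $|k|/|\xi|\le C/(\iota\delta s_*)$, the inviscid part of $\partial_\Phi\pi_b$ is $2\Omega b_\theta/\xi_r$. The inviscid part of the equation is therefore
\[
\iota\,\partial_\sigma b_{\rm t}=(g+2\Omega e_\theta)(\hat k\cdot b_{\rm t})-2\Omega b_\theta\hat k .
\]
Written in the basis $(e_1,e_2)$, this yields
\begin{equation}\label{coef}
\mathsf M\approx\begin{pmatrix}0&\ell/\eta_*\\ \ell\eta_*&1\end{pmatrix},\qquad\frac\omega{\ell e^{3\sigma}}\approx1,\qquad z_0\approx1 .
\end{equation}
The sign $\approx$ means equality on the patch up to $O(\delta^{n_0})$, where $n_0$ is as large as we please if first $n_1$ and then $n_2$ are large. Put $\tilde B=(B_1,B_2/\eta_*)$. Up to errors of the same kind in the coefficients, \eqref{stress} becomes
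\begin{equation}\label{stress2}
\cT=c_*\int\Big\langle e^{-2\sigma}\big((1+\eta_*^2)\tilde B_2-\ell^{-1}\tilde B_1\big)B+e^{\sigma}\big(\Sigma(Z)-\Sigma(Z_0)\big)\Big\rangle d\sigma,\qquad c_*\asymp\frac{y^{1/2}}L .
\end{equation}

The model \eqref{coef}, linearised at zero, acts on the first harmonic of $\tilde B$ by the symmetric matrix
\[
\begin{pmatrix}-(p-1)\ell e^{3\sigma}&\ell\\ \ell&1-\ell e^{3\sigma}\end{pmatrix}.
\]
Let $\Lambda(\sigma)$ be its top eigenvalue and $\mathsf e(\sigma)$ its positive unit eigenvector. Let $\sE=\exp\int\Lambda$, normalised by $\max\sE=1$. The function $\Lambda$ decreases, with $\Lambda\asymp\ell$ for $\sigma\le-C$ and $\Lambda\asymp-\ell e^{3\sigma}$ for $\sigma\ge C$. By \eqref{delta} and $\ell\ge cL^{1/4}$, the weight $\sE$ is flat within distance one of both ends of the interval. Functions with weight $\sE$ are cut off there without comment.

Let $B(A)$ solve \eqref{B} with $\tilde B=A\,\sE\,\mathsf e\cos\Phi$ at $\sigma=\log\delta$, and let $\cT(A)$ be its stress.

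\begin{proposition}\label{prop:pulse}
There is $C_0=C_0(p)$, independent of $K$, and for each patch a moderate number $A_*\ge R^{-C_0}$, such that the following holds.
\begin{itemize}
\item[(a)] For $|A|\le A_*$ the solution exists on the whole interval and lies in $\sE\cO(1)$, including derivatives in $A$. The equation linearised at $B(A)$, with zero initial data and a mean-free source in $\sE\cO(1)$, has a solution in $\sE\cO(1)$. Weights depending only on the slow variables are preserved.
\item[(b)] We have $\cT(A)=A^2\hat\cT(A)$ with $\hat\cT_1(0)\ge R^{-2}$ and $\hat\cT_2(0)\asymp\eta\hat\cT_1(0)$. Moreover $|\partial_A\hat\cT|\le R^{C_0}$ for $|A|\le R^{-C_0}$.
\item[(c)] If $y\ge L^{-1/10}$ on the patch, then $\cT_1(A_*)\ge L$ and $\cT_2(A_*)=(1+o(1))\,\eta\,\cT_1(A_*)$.
\end{itemize}
\end{proposition}

\begin{proof}
Norms refer to the variable $\Phi$. Note that $\ell$, $\eta_*^{-1}$ and $\int\omega\,d\sigma$ are bounded by fixed powers of $R$.

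\emph{Step 1: small solutions.} For the linearised model with a source $\omega\,\partial_\Phi\mathsf h$, Fourier expansion gives
\[
\tfrac12\partial_\sigma\|\tilde B\|_2^2\le\Lambda\|\tilde B\|_2^2-\omega\big(\|\tilde B_\Phi\|_2^2-\|\tilde B\|_2^2\big)+\omega\|\tilde{\mathsf h}\|_2\|\tilde B_\Phi\|_2 .
\]
On any subinterval with left end $\sigma'$, and for every $j$, it follows that
\begin{equation}\label{linest}
\sup\Big\|\frac B\sE\Big\|_{H^j}^2+\int\omega\Big\|\frac B\sE\Big\|_{H^{j+1}}^2\le R^C\Big(\Big\|\frac B\sE(\sigma')\Big\|_{H^j}^2+\int\omega\Big\|\frac{\mathsf h}\sE\Big\|^2_{H^j}\Big).
\end{equation}
The errors in \eqref{coef} are absorbed. For small $B$, the nonlinear part $\mathsf h$ of $\Sigma$ satisfies $\|\mathsf h\|_{H^2}\le C\|B\|_{H^2}\|B\|_{H^3}$. We apply the contraction principle in the norm \eqref{linest} with $j=2$. If
\[
\|B(\sigma')\|_{H^2}\,\sup\sE/\sE(\sigma')\le CR^{-C_0}
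\]
and $C_0$ is large, the solution exists on the subinterval and agrees with the linear one up to a relative error $R^{C-C_0}$. For $|A|\le R^{-C_0}$ this applies on the whole interval, and the first three derivatives in $A$ are bounded by $R^C$ in the same norm. This gives the bound on $\partial_A\hat\cT$. On patches not covered by (c) we put $A_*=R^{-C_0}$.

\emph{Step 2: the linear stress.} The linear solution of the model is $\tilde B=A\,X(\sigma)\cos\Phi$. The ratio $x=X_2/X_1$ solves
\[
x'=\ell(1-x^2)+\big(1+(p-2)\ell e^{3\sigma}\big)x .
\]
So it stays between $1$ and the increasing ratio $\mathsf e_2/\mathsf e_1$. Hence $X\cdot\mathsf e\ge|X|/\sqrt2$ and $|(\log X\cdot\mathsf e)'-\Lambda|\le\sqrt2|\mathsf e'|$. Since $\mathsf e$ turns monotonically, $|X|\asymp\sE$. Also $X_1\asymp X_2$ for $\sigma\le C$.

The quadratic part of $\Sigma(Z_0+u)$ in the model is $\frac{p-2}2\big((p-1)u_1^2+u_2^2,\ 2u_1u_2\big)$. Thus both terms of \eqref{stress2} contribute nonnegatively to both components of $\hat\cT(0)$. The integrals of $e^{-2\sigma}\sE^2$ and $e^\sigma\sE^2$ are comparable to $\mathcal I_0=\int_{|\sigma|\le C}\sE^2\ge c/\ell$. We obtain $\hat\cT_1(0)\asymp c_*\mathcal I_0$ and $\hat\cT_2(0)\asymp c_*\eta\mathcal I_0$, which proves (b).

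\emph{Step 3: large solutions.} Let $y\ge L^{-1/10}$, so that $|\mathsf M|\le L^{1/2}$. Define $\sigma_1$, $A_*$ and $\sigma_2$ by
\[
\sigma_1=-(2C_0+10)\log L,\qquad A_*\sE(\sigma_1)=R^{-C_0},\qquad\ell e^{3\sigma_2}=\sqrt{L\log(1/\delta)} .
\]
Then $1/\sE$ is moderate on $[\sigma_1,\sigma_2]$. For $|A|\le A_*$, Step 1 applies up to $\sigma_1$.

Beyond $\sigma_1$ we use $Z_\sigma=\mathsf M(Z-Z_0)+Z_0'+\omega\,\partial_\Phi^2\Sigma$. At a spatial maximum of $|Z|$ the function $|\Sigma|$ is maximal too, so $Z\cdot\partial_\Phi^2\Sigma\le0$ there. Therefore
\[
|Z|\le\exp(CL^{1/2}\log L)\le1/\delta .
\]
Next, $\Sigma$ solves a system $\Sigma_\sigma=\omega\mathsf A(\sigma,\Sigma)\Sigma_{\Phi\Phi}+\mathsf h(\sigma,\Sigma)$. By \eqref{nondeg}, $\omega\mathsf A\ge\delta^C$, and each derivative of the coefficients is bounded by a power of $1/\delta$. Testing with $\Sigma_{\Phi\Phi}$ bounds $\|\Sigma_\Phi\|_2$ by such a power.

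Now differentiate $j-1$ times and test with $\partial_\Phi^{j+1}\Sigma$. The leading commutator terms are products of at least two derivatives of $\Sigma$, of total order $j+1$. By the Gagliardo--Nirenberg inequality their $L^2$ norms are at most $\delta^{-C_j}(1+\|\partial_\Phi^{j+1}\Sigma\|_2)^{1-1/(2j)}$, so they are absorbed. Hence the solution exists on the whole interval, and
\begin{equation}\label{smooth}
\|B\|_{H^j}\le\delta^{-C_j}\qquad\text{for all }j .
\end{equation}
The same argument gives \eqref{smooth} for the small solutions on all other patches.

Since $p>2$,
\begin{equation}\label{mono}
\big(\Sigma(Z)-\Sigma(Z_0)\big)\cdot B_\Phi\ge c\big(|B_\Phi|^2+|B_\Phi|^p\big).
\end{equation}
The energy estimate gives $\log\|B(\sigma_2)\|_2\le CL^{1/2}\log L-c\,\ell e^{3\sigma_2}$. By \eqref{delta}, this norm is smaller than any power of $\delta$. By interpolation with \eqref{smooth}, so is $\|B(\sigma_2)\|_{H^2}$. Thus Step 1 applies again from $\sigma_2$ on.

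\emph{Step 4: proof of (a).} Where Step 1 applies, the equation linearised at $B(A)$ is an $O(R^{C-C_0})$ perturbation of the model, so it satisfies \eqref{linest} with $j=0$. On $[\sigma_1,\sigma_2]$ we use $\Sigma'\ge\delta^C$ and Gronwall's inequality, which costs the moderate factor $\exp(CL^{1/2}\log L)$. So \eqref{linest} holds on the whole interval for $j=0$, with a moderate constant.

Commuting with $\partial_\Phi$ and using \eqref{smooth} gives it for all $j$. Since $1/\omega$ is moderate, every mean-free source can be written in the required form. The function $B_\Phi$ solves the linearised equation, so all $\Phi$-derivatives of $B$ carry the weight $\sE$. Derivatives in $A$ and in the slow variables solve that equation with sources made of lower derivatives, and derivatives in $\sigma$ are read off from \eqref{B}. Induction proves (a).

\emph{Step 5: proof of (c).} Let $A=A_*$ and $\mathcal I=\int e^{-2\sigma}\av{|\tilde B|^2}d\sigma$. The interval $[\sigma_1-1/\ell,\sigma_1]$ alone gives $\mathcal I\ge L^{10}$. Testing \eqref{B} with $e^{-2\sigma}B$ and using \eqref{mono}, we get $\int e^\sigma\av{|B_\Phi|^p}\le C\mathcal I$. Since $\int e^\sigma d\sigma\le L$, H\"older's inequality yields
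\begin{equation}\label{viscsmall}
\int e^\sigma\av{1+\nu+|\Sigma|}\,d\sigma\le C\big(L+L^{1/p}\mathcal I^{1-1/p}\big)\le\mathcal I/L .
\end{equation}
The function $u=\tilde B_1-\tilde B_2$ solves
\[
u_\sigma=-\ell u+O(|\tilde B|)+\omega\,\partial_\Phi\big(\nu(z_0+u_\Phi)\big).
\]
We test with $e^{-2\sigma}u$ and use $-(z_0+u_\Phi)u_\Phi\le\frac14$ together with \eqref{viscsmall}. This gives
\[
\int e^{-2\sigma}\av{u^2}\,d\sigma\le C(\ell^{-1}+L^{-1})\,\mathcal I=o(\mathcal I).
\]
So the first term of \eqref{stress2} is $\frac12c_*(1+\eta_*^2)\,\mathcal I\,\big(1+o(1),\ \eta_*(1+o(1))\big)$. By \eqref{viscsmall} the second is $o(c_*\eta\mathcal I)$.
\end{proof}

\subsection{Realisation of the stress}\label{ssec:real}
We fix $K>2+11(2C_0+30)$. Each patch carries a strong and a weak pulse for each of the two signs of $e_2$, and we write $\cT^\pm$ accordingly. Their amplitudes $A$ are functions of $\mathsf x$ and the slow variables.

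\begin{lemma}\label{lem:real}
There are amplitudes in $\zeta\cO(1)$ such that the stresses $\int_0^1\cT(A)\,d\mathsf x$ of all pulses add up to $T$. For any $\cE\in\zeta^2\cO(\ep^s)$ independent of $\vartheta$, there are variations in $\zeta\cO(\ep^s)$ of the weak amplitudes for which the first variation of this sum is $\cE$.
\end{lemma}

\begin{proof}
Let $\chi\in\cO(1)$ be a cut-off which vanishes for $y\le2L^{-1/10}$ and equals one for $y\ge CL^{-1/10}$. Put $T^{\rm s}=\chi(T-L^{-K}\hat g)$. By \eqref{cone} and Proposition \ref{prop:pulse}(c), on the $j$-th patch
\[
\chi_j^2T^{\rm s}=x_+\cT^+(A_*)+x_-\cT^-(A_*),\qquad0\le x_\pm\le\tfrac12,\quad x_\pm\in\cO(1).
\]
We give the strong pulses the amplitudes $A_*\phi(n\mathsf x)\,\phi(n(x_\pm-\mathsf x))$, where $\phi$ is a smooth step from $0$ to $1$ on $[0,1]$. Since $\cT$ is moderate, we can choose a moderate $n$ such that their total stress is $T^{\rm s}+O(\delta)$. The error is supported in the support of $\chi$.

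The remainder is $T^{\rm w}=(1-\chi)T+\chi L^{-K}\hat g+O(\delta)$. It lies in $\zeta^2\cO(1)$, the ratio $\zeta^2/T^{\rm w}_\parallel$ is moderate, and $|T^{\rm w}_\perp|=o(\eta)T^{\rm w}_\parallel$. Where $\chi\ne1$ we have $R\le Cy^{-11}$, so the choice of $K$ gives $|T^{\rm w}|\le R^{-2C_0-30}$ everywhere.

We give the weak pulses the amplitudes $\chi_j\zeta\alpha_\pm\phi_0(\mathsf x)$, with a fixed bump $\phi_0$, and require
\[
\sum_\pm\alpha_\pm^2\int_0^1\phi_0^2\,\hat\cT^\pm(\chi_j\zeta\alpha_\pm\phi_0)\,d\mathsf x=\zeta^{-2}T^{\rm w}.
\]
With $\hat\cT^\pm(0)$ in place of $\hat\cT^\pm$, this is a linear system for $\alpha_\pm^2$. By Proposition \ref{prop:pulse}(b) its solution satisfies $\zeta^2\alpha_\pm^2\asymp T^{\rm w}_\parallel/\hat\cT^\pm_1(0)$, so $\zeta\alpha_\pm\le R^{-C_0-10}$. In this range the full system is a $C^1$ perturbation of relative size $O(R^{-7})$. The implicit function theorem gives solutions with $\alpha_\pm,1/\alpha_\pm\in\cO(1)$, and the inverse Jacobian lies in $\cO(1)$. Both claims follow from $\sum\chi_j^2=1$.
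\end{proof}

\section{Proof of the main results}

\subsection{Correction of the residual}
For a pulse with profile $b$, where $\xi\cdot b=0$ and $\av b=0$, we define the solenoidal field
\[
W(b)=-\ep\operatorname{curl}\big(|\xi|^{-2}\xi\times\partial_\Phi^{-1}b\big).
\]
Let $b^0$ be the profiles given by Lemma \ref{lem:real}. We consider fields $u=\bar u+W$, $W=\sum W(b)$, where $\bar u$ is axisymmetric and solenoidal and may depend on $\vartheta$, and
\begin{equation}\label{ansatz}
\bar u-U\in\zeta^2\cO(\ep^{1-\kappa}),\qquad b-b^0\in\zeta\sE\,\cO(\ep^\kappa).
\end{equation}
Bounds on axisymmetric fields refer to $\psi,w,\Omega$ and the pressure. By \eqref{chain} and \eqref{eik}, on each pulse
\[
W=\ep^{1/2}b+\cO(\ep^{1-\kappa}),\qquad Du=e_r\odot g+\xi\odot b_\Phi+\cO(\ep^{1/2-\kappa}).
\]
By \eqref{nondeg}, $1/|D|$ is moderate on the segment from $D\bar u$ to $Du$. Hence Taylor's formula for the stress can be used within our classes. The pulses have disjoint supports, and we obtain two facts about the residual of $u$.

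\emph{The oscillating part.} On a pulse, the part of the residual with mean zero in $\Phi$ is
\begin{equation}\label{waveres}
\ep^{1/2}\mathcal P(b,\pi_b)+\zeta\sE\,\cO(\ep^{1-\kappa}).
\end{equation}
Here we used that the leading self-interaction $(b\cdot\xi)b_\Phi$ vanishes. Changing $(b,\pi_b)$ by $\zeta\sE\,\cO(\ep^s)$ changes the remainder by $\zeta\sE\,\cO(\ep^{1+s-\kappa})$. Changing $\bar u$ by $\cO(\ep^s)$ changes it by $\zeta\sE\,\cO(\ep^s)$.

\emph{The mean part.} The mean of the residual in $\Phi$ is given by \eqref{res} and \eqref{chain}, with
\[
\bS=\av{S_{\ep\rho}(Du)}-\ep^{-1}\av{W\otimes W}.
\]
Since $\av{DW}=0$, the tensor $\bS-S_{\ep\rho}(D\bar u)$ vanishes to second order in $b$. So changing $b$ by $\zeta\sE\,\cO(\ep^s)$, $s\ge\kappa$, changes $\bS$ by $\zeta^2\cO(\ep^s)$. Up to $\zeta^2\cO(\ep^{s+\kappa})$, the $\vartheta$-mean of $(\bS_{r\theta},\bS_{rz})$ changes by the first variation of \eqref{stress} at $b^0$, integrated in $\mathsf x$. Changing $\bar u$ by $\zeta^2\cO(\ep^s)$ changes $\bS$ by $\zeta^2\cO(\ep^{s-\kappa})$.

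Let $[\cR]$ be the mean of $\cR$ in $\vartheta$ and $\tilde\cR=\cR-[\cR]$. We say that $u$ has \emph{accuracy} $s$ if the following holds modulo flat terms:
\begin{itemize}
\item[(i)] the expression \eqref{waveres} lies in $\zeta\sE\,\cO(\ep^{1/2+s})$;
\item[(ii)] $\tilde\cR_\theta$, $\tilde\cR_z$ and $\ep^{-1}\tilde\cR_r$ lie in $\zeta^2\cO(\ep^{s-2\kappa})$;
\item[(iii)] $[\cR]$ has the form \eqref{bg}, with $\sa\in\zeta^2\cO(\ep^{1+s-2\kappa})$ and with some $\cE\in\zeta^2\cO(\ep^s)$ in place of $T$.
\end{itemize}
By Lemmas \ref{lem:bg} and \ref{lem:real}, the field $U+\sum W(b^0)$ has accuracy $\kappa$.

\begin{lemma}\label{lem:iter}
If $u$ satisfies \eqref{ansatz} and has accuracy $s\ge\kappa$, then accuracy $s+\kappa$ is reached by changing $\bar u$ by $\zeta^2\cO(\ep^{1+s-2\kappa})$ and the pairs $(b,\pi_b)$ by $\zeta\sE\,\cO(\ep^s)$.
\end{lemma}

\begin{proof}
\emph{Step 1: the error (ii).} We add
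\[
\Gamma'=-\ep\Pi\,\partial_+^{-1}\tilde\cR_\theta,\qquad\psi'=-\ep\Pi N^{-1}\partial_-^{-1}\partial_+^{-1}\tilde\cR_z .
\]
By \eqref{chain}, the fast time derivatives of $\Gamma'$ and $w'=\psi'_y$ cancel $\tilde\cR_\theta$ and $\tilde\cR_z$ up to $\zeta^2\cO(\ep^{s-\kappa})$. All other new terms in these two equations lie in $\zeta^2\cO(\ep^{1+s-4\kappa})$. The updated $\tilde\cR_r$ stays in its class, and the pressure $-N^{-1}\partial_-^{-1}\tilde\cR_r$ improves it by a factor $\ep^\kappa$. So (ii) holds with $s+\kappa$.

Since $[\Gamma']=[w']=0$, the form (iii) is kept. Changes of radial fluxes are included in $\cE$, and changes of axial fluxes and of $[\cR_r]$ are included in $\sa$. They respect the bounds in (iii).

\emph{Step 2: the error $\sa$.} We split $\sa$ by a dyadic partition of unity in $\varrho$. At its own scale each piece is supported in $\{y\le C,\ q\le C\}$. Take $C'\gg C$. On $C'\le y\le2C'$ the background has $w=0$, and $\Omega$ is close to a multiple of $y^{-1-a}$. So $\{1,\Gamma\}$ and $\{y,\Omega,y\Omega\}$ are uniformly linearly independent there. We can thus find bumps $(\Omega',w')$ in this interval, linear in the piece, such that
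\[
\int w'=\int\Gamma'=\int(\Gamma w'+\sa_\theta)=\int(2\Omega\Omega'-\sa_r)=\int(\pi'+\sa_z)=0,\qquad\pi'=\int_0^y(2\Omega\Omega'-\sa_r).
\]
We add $(\Omega',w',\pi')$ to $\bar u$. This cancels $\sa_r$. The expressions $\Gamma'_\bt+\partial_\bz(\Gamma w'+\sa_\theta)$ and $w'_\bt+\partial_\bz(\pi'+\sa_z)$ have integral zero in $y$. Their primitives from the axis are therefore supported at the same scale, and they keep the weight $\zeta^2$ because $\zeta$ is nondecreasing in $y$. We include them in $\cE$, together with the new radial fluxes. Every remaining term contains an extra factor $\bar u-U$ or comes from the stress. Hence $\sa$ now has the size required for accuracy $s+\kappa$, and (ii) is not affected at this accuracy.

Steps 1 and 2 change \eqref{waveres} by $\zeta\sE\,\cO(\ep^{1+s-2\kappa})$, which is allowed since $3\kappa<\frac12$.

\emph{Step 3: the errors (i) and $\cE$.} By Proposition \ref{prop:pulse}(a), we cancel the part of \eqref{waveres} orthogonal to $\xi$ by solving the pulse equation linearised at $b^0$. The part along $\xi$ is cancelled by $\pi_b$. The correction lies in $\zeta\sE\,\cO(\ep^s)$, so $\cE$ stays in $\zeta^2\cO(\ep^s)$.

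Next we add $A'\partial_Ab^0$, with its pressure, to the weak pulses. Here $A'$ is given by Lemma \ref{lem:real} for the updated $\cE$. These terms solve the homogeneous linearised pulse equation and cancel $\cE$ to first order. By \eqref{ansatz}, the errors of linearisation are smaller by a factor $\ep^\kappa$.

Finally, this step changes $\bS$ by $\zeta^2\cO(\ep^s)$. It therefore changes the quantities in (ii) by $\zeta^2\cO(\ep^{s-\kappa})$ and $\sa$ by $\zeta^2\cO(\ep^{1+s})$. Both are compatible with accuracy $s+\kappa$.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{thm:main}]
We apply Lemma \ref{lem:iter} with $s=n\kappa$ for $n=1,2,\dots$. We multiply the stream functions, swirls, vector potentials and pressures of the $n$-th correction by cut-offs $\chi(\varrho/\varrho_n)$. If $\varrho_n\to0$ fast enough, the sum is locally finite for $\varrho>0$ and differs from the $n$-th approximation by $\cO(\ep^{n\kappa})$, as in Borel's lemma. So its residual is flat. For $Y\le\delta$ the sum is the core of Lemma \ref{lem:core}(a), which is smooth across the axis.

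Now we substitute $\vartheta$ and the phases and return to the original units. Each derivative costs a fixed power of $\varrho$. We obtain a solenoidal field $u$ and a pressure which are smooth on $([-t_0,0]\times\overline{\mathcal B})\setminus\{0\}$, for a small $t_0>0$ and a small ball $\mathcal B$ around the origin. All derivatives of their residual in \eqref{eq} tend to zero at the space-time origin.

Let $\phi\in C_c^\infty(\mathcal B)$ be radial and equal to one near $0$. Let $u'$ be Bogovski\u{\i}'s solution of $\Div u'=u\cdot\nabla\phi$, compactly supported in an annulus inside $\mathcal B$. It is smooth up to $t=0$. Put $v=\chi(t)(\phi u-u')$, where $\chi$ vanishes near $-t_0$ and equals one near $0$, and multiply the pressure by $\chi\phi$. Define $f$ by \eqref{eq}. Then $f$ is smooth on $\{t\le0\}$, including the origin. If $t_0$ and $\mathcal B$ are small, it extends to an element of $C_c^\infty(\mathcal U)$.

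On the axis $u=w_0e_z$. Hence $|v(t,0)|\ge c\tau^{\gamma-1}$, and $1-\gamma=\frac{p-1+ph}2$. On the set $\{1\le Y\le2,\ |z|\le\tau^\gamma\}$ the swirl gives $|v|\ge c\tau^{\gamma-1}$. Therefore $\|v(t)\|_{L^6}^6\ge c\tau^{7\gamma+2\beta-6}\to\infty$, and Sobolev's inequality gives $\|\nabla v(t)\|_{L^2}\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For $p\ge\frac{11}5$, global strong solutions exist by \cite[Chapter 5]{MNRR}; a Galilean transformation reduces the problem to data with mean zero. Let $2<p<\frac{11}5$, and take $f$ and $v$ from Theorem \ref{thm:main}. Let $\tilde v$ be a weak solution with force $f$ and $\tilde v(0)=0$. The energy inequality and the monotonicity of $S$ give
\[
\|(\tilde v-v)(t)\|_{L^2}^2\le2\int_0^t\|\nabla v\|_{L^\infty}\|\tilde v-v\|_{L^2}^2\,dt',\qquad t<t_* .
\]
So $\tilde v=v$ on $[0,t_*)$, and $\tilde v$ does not belong to $L^\infty(0,t_*;W^{1,2})$.
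\end{proof}

\end{document}
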